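\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\D}{\Delta}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The double layer potential and BMO]{The double layer potential and the mean oscillation of the normal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every set of locally finite perimeter the $L^p$ norm of the harmonic double layer operator, truncated at $1$, is comparable to the $BMO$ norm of the unit normal. For a bounded set the operator is compact if and only if the normal is in $VMO$. This gives a converse to the compactness theorems of Fabes--Jodeit--Rivi\`ere and Hofmann--Mitrea--Taylor that involves no other operator and no a priori regularity of the boundary.
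\end{abstract}

\keywords{Double layer potential, BMO, median method, sets of finite perimeter.}
\subjclass[2020]{42B20, 31B10, 28A75}

\maketitle

\section{Introduction}

Let $n\ge 2$ and $d=n-1$. Throughout, $\Om\subset\R^n$ is a set of locally finite perimeter such that neither $\Om$ nor its complement is a null set. We write $\partial^*\Om$ for its reduced boundary, $\nu$ for the outer unit normal, $\si$ for the restriction of $\mathcal H^{d}$ to $\partial^*\Om$, and $\Sigma$ for the support of $\si$. The double layer operator, also called the Neumann--Poincar\'e operator, is
$$
Kf(x)=\lim_{t\to0}\frac1{\omega}\int_{|x-y|>t}\frac{\ip{\nu(y)}{y-x}}{|x-y|^n}f(y)\,d\si(y),\qquad \omega=\mathcal H^d(S^{n-1}).
$$
Since $\partial^*\Om$ is rectifiable, the limit exists $\si$-a.e.\ when $f$ is bounded and has bounded support (see \cite[Ch.~20]{Mat} and \cite{To}). We denote by $\|K\|_p\in[0,\infty]$ the $L^p(\si)$ operator norm of $K$ on such functions. If it is finite, $\|K\|_{p,{\rm ess}}$ is the distance from $K$ to the compact operators on $L^p(\si)$.

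A surface ball is a set $\D=\D(x,r)=B(x,r)\cap\Sigma$ with $x\in\Sigma$. Put
$$
f_\D=\frac1{\si(\D)}\int_\D f\,d\si,\qquad \osc(f;\D)=(|f-f_\D|)_\D,\qquad \delta(R)=\sup_{x\in\Sigma,\ r\le R}\osc(\nu;\D(x,r)).
$$
Thus $\|\nu\|_{BMO}=\sup_R\delta(R)$, and $\nu\in VMO$ means that $\delta(0+)=0$. Uniform rectifiability, which for us includes the Ahlfors regularity of $\si$, is recalled in Section~\ref{ur}.

Our main results are the following two theorems.

\begin{theorem}\label{main}
Let $1<p<\infty$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item If $\Om$ is uniformly rectifiable, then
\begin{equation}\label{upper}
\|K\|_p\le C\|\nu\|_{BMO},
\end{equation}
where $C$ depends only on $n,p$ and the uniform rectifiability constants.
\item Let $\Om$ be arbitrary, and suppose that
\begin{equation}\label{test}
\|K\chi_F\|_{L^p(\si)}\le\e\,\si(F)^{1/p}
\end{equation}
for all bounded Borel sets $F$. Then $\|\nu\|_{BMO}\le c_n\e$.
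\end{enumerate}
Moreover, for every $\Om$,
\begin{equation}\label{equiv}
c_{n}^{-1}\|\nu\|_{BMO}\le\min\{1,\|K\|_p\}\le c_{n,p}\|\nu\|_{BMO}.
\end{equation}
\end{theorem}

\begin{theorem}\label{comp}
Let $\Om$ be bounded and $1<p<\infty$. Then $K$ is compact on $L^p(\si)$ if and only if $\nu\in VMO$. Furthermore, $\delta(0+)\le c_n\|K\|_{p,{\rm ess}}$ whenever $K$ is bounded, and $\|K\|_{p,{\rm ess}}\le C\delta(0+)$ whenever $\Om$ is uniformly rectifiable, with $C$ as in Theorem \ref{main}.
\end{theorem}

\begin{remark}
In part (ii) and in the necessity part of Theorem \ref{comp}, the set $\Om$ is not assumed to be open, and $\si$ is not assumed to be Ahlfors regular or even doubling. When $K$ is small or compact, the Ahlfors regularity of $\si$ and the Reifenberg flatness of $\Sigma$ are obtained in the course of the proof.
\end{remark}

Let us describe the earlier work on these questions and what is added to it here.

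\begin{list}{\labelitemi}{\leftmargin=1em}
\item \emph{Sufficiency.} Compactness of $K$ is what allows one to solve the Dirichlet and Neumann problems by Fredholm theory. Fabes, Jodeit and Rivi\`ere \cite{FJR} proved it for $C^1$ domains, and Hofmann \cite{Ho} for domains given locally by functions with gradient in $VMO$. Hofmann, Mitrea and Taylor \cite{HMT} extended it to regular Semmes--Kenig--Toro domains, that is, to the vanishing chord-arc domains of \cite{KT}. So the implication from $VMO$ to compactness is essentially known.

The best bound for the norm that we know of is due to Mar\'in, Martell, D.~Mitrea, I.~Mitrea and M.~Mitrea \cite{MMMMM}. It has the form $C_m\delta\log^{(m)}(1/\delta)$ for small $\delta=\|\nu\|_{BMO}$, where $\log^{(m)}$ is the logarithm iterated any fixed number of times. Estimate (\ref{upper}) removes the logarithm, and by part (ii) it cannot be improved for any $\Om$, apart from the constant.

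\vskip 2mm
\item \emph{Necessity.} David \cite{D82} and Semmes \cite{Se} related the smallness of $\|\nu\|_{BMO}$ to the almost orthogonality of Hardy spaces, that is, to the almost self-adjointness of the Cauchy or Clifford--Cauchy integral. The converse to the compactness theorem proved in \cite{HMT} assumes an Ahlfors regular boundary and a two-sided local John condition. It requires the compactness of $K$ \emph{and} of all the commutators $[\nu_j,R_k]$, where $R_k$ are the Riesz transforms on the boundary. The converse results in \cite{MMMMM,GHA} again involve such commutators or the Clifford--Cauchy integral.

These extra operators have $\nu(x)-\nu(y)$ in their kernels, so they measure the oscillation of $\nu$ directly, as in the theorems of Coifman--Rochberg--Weiss \cite{CRW} and Uchiyama \cite{U}. The kernel of $K$ does not contain $\nu(x)$, and at any one scale it does not detect a stack of close parallel sheets with alternating normals. To the best of our knowledge, the question whether $K$ alone determines the regularity of the boundary has remained open. Theorems \ref{main} and \ref{comp} answer it.

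\vskip 2mm
\item \emph{The method.} We start from the median method of Lerner, Ombrosi and Rivera-R\'ios \cite{LOR}; see \cite{Hy,LL} for later developments. There a commutator is tested on the sets where the symbol $b$ lies above or below a median, and the result is examined on a distant set, so that no cancellation occurs. In other words, two characteristic functions detect the $L^1$ norms of all the functions $b(x)-b(\cdot)$ at once. The functions $y\mapsto\ip{\nu(y)}{y-x}$ also span a space of bounded dimension, and so a bounded number of characteristic functions do the same for $K$ (Lemma \ref{median}). This controls $\nu$ up to sign. The sign, and with it the upper density of $\si$, is then recovered by following a barycenter through all smaller scales.
\end{list}

\vskip 2mm
In short, the new points are the necessity of $BMO$ and $VMO$ for the single operator $K$, its validity for all sets of locally finite perimeter, and the linear dependence in both directions.

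Section \ref{prel} collects the geometric tools. The two theorems are proved in Section \ref{proofs}, and Section \ref{rem} contains an example and two complements. The letters $c,c_n$ denote positive constants that depend only on $n$ and may change from line to line.

\section{Preliminaries}\label{prel}

\subsection{Sets of finite perimeter}
The following facts can be found in \cite{Mag}. We have $\Sigma=\overline{\partial^*\Om}$ and
\begin{equation}\label{gg}
\int_\Om\operatorname{div}X\,dz=\int\ip{X}{\nu}\,d\si\qquad(X\in C^1_c(\R^n;\R^n)).
\end{equation}
In particular, $\chi_\Om$ is a.e.\ constant on every connected open set disjoint from $\Sigma$. Set
$$
\Theta(x,r)=r^{-d}\si(B(x,r)),\qquad m(x,r)=r^{-n}\min\{|B(x,r)\cap\Om|,|B(x,r)\setminus\Om|\}.
$$
The relative isoperimetric inequality reads
\begin{equation}\label{iso}
m(x,r)\le c_n\Theta(x,r)^{n/d}.
\end{equation}
By De Giorgi's theorem, if $x\in\partial^*\Om$ and $r\to0$, then $(\Om-x)/r$ converges in $L^1_{\rm loc}$ to the half-space $\{z:\ip z{\nu(x)}<0\}$, and $\Theta(x,r)$ has a positive limit.

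We will twice use the following consequence. Suppose that $\theta>0$ and that
\begin{equation}\label{decay}
\Theta(x,r)\le\theta\ \Longrightarrow\ \Theta(x,r/4)\le\tfrac12\Theta(x,r)\qquad(x\in\partial^*\Om,\ r<R).
\end{equation}
Then $\Theta(x,r)>\theta$ for all such $x$ and $r$, because otherwise $\Theta(x,4^{-k}r)\to0$. Hence $\Theta(x,r)\ge2^{-d}\theta$ for all $x\in\Sigma$ and $r<R$.

\begin{lemma}\label{reg}
There is $\gamma_n>0$ with the following property. Let $0<R\le\infty$, and assume that for all $x\in\Sigma$ and $r<R$ there is a unit vector $N$ such that
$$\int_{B(x,r)}|\nu-N|\,d\si\le\gamma_n\si(B(x,2r)).$$
Then $c_n^{-1}\le\Theta(x,r)\le c_n$ for all $x\in\Sigma$ and $r<R/2$.
\end{lemma}

\begin{proof}
Let $\varphi$ be smooth and supported in $B(x,r)$, with $\chi_{B(x,r/2)}\le\varphi\le1$ and $|\nabla\varphi|\le 4/r$. We use that $1\le\ip\nu N+|\nu-N|$, apply (\ref{gg}) to $X=\varphi N$, and note that $\int_{\R^n}\nabla\varphi=0$. This gives
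\begin{equation}\label{cacc}
\si(B(x,r/2))\le 4r^dm(x,r)+\gamma_n\si(B(x,2r)).
\end{equation}
By (\ref{iso}), $\Theta(x,s/4)\le c\big(\Theta(x,s)^{1/d}+\gamma_n\big)\Theta(x,s)$ for $s<2R$. So (\ref{decay}) holds with $\theta=\theta(n)$ if $\gamma_n$ is small, and the lower bound follows.

For the upper bound we use an absorption argument of Simon \cite{Si}. Fix $x_0\in\Sigma$ and $r_0<R/2$. Call $(x,s)$ admissible if $x\in\Sigma$ and $B(x,8s)\subset B(x_0,8r_0)$, and let $S<\infty$ be the supremum of $\si(B(x,s))$ over admissible pairs. If $(x,s)$ is admissible, then $\D(x,4s)$ is covered by at most $c_n$ balls $B(x',s/2)$ with $x'\in\D(x,4s)$, and each $(x',s/2)$ is admissible. Hence (\ref{cacc}) with $r=2s$ yields $S\le cr_0^d+c_n\gamma_nS$. For small $\gamma_n$ we get $\si(B(x_0,r_0))\le S\le 2cr_0^d$.
\end{proof}

\subsection{Flatness and barycenters}
Define
$$
\beta(x,r)=\kappa_nr^{-n-1}\int_{\Om\cap B(x,r)}(x-z)\,dz,
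$$
where $\kappa_n$ is chosen so that $\beta(x,r)=e$ when $\Om=\{z:\ip{z-x}e<0\}$ and $|e|=1$. The function $\beta$ is continuous, and $\beta(x,r)\to\nu(x)$ as $r\to0$ for $x\in\partial^*\Om$.

We say that $\Sigma$ is \emph{$\eta$-flat below $R$} if for all $x\in\Sigma$ and $r<R$ there is a unit vector $e$ such that $|\ip{z-x}e|\le\eta r$ for every $z\in\D(x,r)$.

\begin{lemma}\label{flat}
There is $\eta_n\in(0,1/4)$ such that if $\Sigma$ is $\eta$-flat below $R$ and $\eta\le\eta_n$, then the sign of $e=e(x,r)$ can be chosen so that, for a.e.\ $z\in B(x,r)$,
\begin{equation}\label{sides}
\chi_\Om(z)=1\ \text{ if }\ \ip{z-x}e<-\eta r,\qquad \chi_\Om(z)=0\ \text{ if }\ \ip{z-x}e>\eta r.
\end{equation}
With this choice,
\begin{equation}\label{bary}
|\beta(y,s)-e|\le c_n\eta\, r/s\qquad(y\in\Sigma,\ B(y,s)\subset B(x,r)).
\end{equation}
\end{lemma}

\begin{proof}
On each of the two caps $B(x,r)\cap\{\pm\ip{z-x}e>\eta r\}$ the function $\chi_\Om$ is a.e.\ constant. If the two constants agree, then $|\beta(x,r)|\le c\eta$. If they differ, then $\beta(x,r)$ is within $c\eta$ of $e$ or $-e$. Thus $|\beta(x,r)|\notin[1/4,3/4]$ when $\eta$ is small.

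For $x\in\partial^*\Om$ we have $|\beta(x,r)|\to1$ as $r\to0$. By continuity, $|\beta(x,r)|\ge3/4$ for all $r<R$, first for $x\in\partial^*\Om$ and then for $x\in\Sigma$. So the constants differ, which is (\ref{sides}). Finally, in $B(y,s)$ the set $\Om$ differs from $\{z:\ip{z-y}e<0\}$ by a set of measure at most $c\eta rs^d$. This gives (\ref{bary}).
\end{proof}

\subsection{Ahlfors regular and uniformly rectifiable boundaries}\label{ur}
The measure $\si$ is Ahlfors regular if $\Theta(x,r)$ is bounded above and away from zero for $x\in\Sigma$ and $r<\diam\Sigma$. In this case $\si=\mathcal H^d|_\Sigma$. In this subsection and in Section \ref{parti}, the constants $C$ and those implied by $\lesssim$ may depend on the regularity and rectifiability constants and on the Lebesgue exponents.

Let $\si$ be Ahlfors regular. Denote by $M$ and $M^\#$ the uncentered Hardy--Littlewood and sharp maximal operators over surface balls, and put $M_qf=M(|f|^q)^{1/q}$. By the John--Nirenberg inequality, there is $C_0\ge1$ such that
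\begin{equation}\label{jn}
(|\nu-\nu_\D|^s)_\D^{1/s}\le C_s\,\delta(C_0r)\qquad(\D=\D(x,r),\ 1\le s<\infty).
\end{equation}
The Fefferman--Stein inequality (see, e.g., \cite{Mar}) states that
\begin{equation}\label{fs}
\|g\|_{L^p(\si)}\lesssim\|M^\#g\|_{L^p(\si)}\qquad(g\in L^p(\si),\ 1<p<\infty),
\end{equation}
provided that $\int g\,d\si=0$ when $\Sigma$ is bounded.

A $d$-dimensional Ahlfors regular set $E\subset\R^m$ is uniformly rectifiable if there are $\theta,L>0$ such that, for all $x\in E$ and $r<\diam E$, a subset of $E\cap B(x,r)$ of measure at least $\theta r^d$ lies in an $L$-Lipschitz image of a ball of radius $r$ in $\R^d$. We call $\Om$ uniformly rectifiable if $\si$ is Ahlfors regular and $\Sigma$ is uniformly rectifiable. Two known theorems will be used.

\begin{list}{}{\leftmargin=2.5em\labelwidth=2em}
\item[(A)] (David; see \cite{D91,DS}.) Let $E$ be uniformly rectifiable, and let $k$ be odd, smooth in $\R^m\setminus\{0\}$ and homogeneous of degree $-d$. Then the maximal truncated singular integral with kernel $k(x-y)$ is bounded on $L^q(\mathcal H^d|_E)$ for $1<q<\infty$.
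\item[(B)] (David and Jerison \cite{DJ}.) Let $E\subset\R^n$ be $d$-dimensional Ahlfors regular. Assume that every ball $B(x,r)$ with $x\in E$ and $r<\diam E$ contains two balls of radius comparable to $r$ that lie in different components of $\R^n\setminus E$. Then $E$ is uniformly rectifiable.
\end{list}

Both statements are quantitative. By (A), $\|K\|_p\le C$ if $\Om$ is uniformly rectifiable.

Height estimates of the next kind go back to Semmes \cite{Se}; see also \cite{HMT,MMMMM}. We give a proof of the local form that we need.

\begin{lemma}\label{height}
Let $\si$ be Ahlfors regular and $\D=\D(x_0,r)$. Then
$$|\ip{x-y}{\nu_\D}|\lesssim r\,\delta(8r)\qquad(x,y\in\D).$$
\end{lemma}

\begin{proof}
We may assume that $\nu_\D\ne0$. We may also assume that $r\le 2\diam\Sigma$, since larger radii give the same set $\D$. Let $N=\nu_\D/|\nu_\D|$ and $h(z)=\ip zN$, and observe that $|\nu-N|\le2|\nu-\nu_\D|$. Fix $\lambda\in(0,1/4)$ such that $4\lambda\si(\D')<\si(\D'')$ whenever $\D''\subset\D'$ are surface balls and the radius of $\D''$ is half that of $\D'$.

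For $\D'=\D(z_0,s)$ with $s\le2r$, let $J(\D')=[a,b]$, where
\begin{align*}
a&=\sup\{t:\si(\D'\cap\{h<t\})\le\lambda\si(\D')\},\\
b&=\inf\{t:\si(\D'\cap\{h>t\})\le\lambda\si(\D')\}.
\end{align*}
Then $h\in J(\D')$ on $\D'$ outside a set of measure at most $2\lambda\si(\D')$. We claim that
\begin{equation}\label{quant}
b-a\lesssim s\alpha,\qquad\text{where }\alpha=(|\nu-N|)_{\D(z_0,4s)}.
\end{equation}
Since $b-a\le2s$, it is enough to consider small $\alpha$.

Take coordinates $z=(z',t)$ in which $z_0=0$ and $N=e_n$, and let $Z=\{|z'|<2s,\ |t|<2s\}$. Choose a smooth $\zeta(z')$ supported in $\{|z'|<2s\}$, with $0\le\zeta\le1$ and $\zeta=1$ for $|z'|\le s$. Put
$$I=\int\zeta\,dz',\qquad U(t)=\frac1I\int\chi_\Om(z',t)\zeta(z')\,dz'\in[0,1].$$
By (\ref{gg}), on $(-2s,2s)$ the distribution $-IU'$ is the image under $h$ of the measure $\zeta\ip\nu N\si$. Hence, for a.e.\ $t\in(a,b)$ and small $\alpha$,
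$$
1-U(t)\ge\frac1I\int_{Z\cap\{h<t\}}\zeta\ip\nu N\,d\si\ge\frac1I\Big(\lambda\si(\D')-\int_Z|\nu-N|\,d\si\Big)\gtrsim1.
$$
In the same way, $U(t)\gtrsim1$. On the other hand, the derivatives of $\chi_\Om$ in $z'$ have total variation at most $\int_Z|\nu-N|\,d\si$ in $Z$. By the Poincar\'e inequality in $z'$,
\begin{align*}
\int_{-2s}^{2s}U(1-U)\,dt&=\frac1{2I^2}\int_{-2s}^{2s}\iint|\chi_\Om(z',t)-\chi_\Om(w',t)|\zeta(z')\zeta(w')\,dz'dw'dt\\
&\lesssim s^{1-d}\int_Z|\nu-N|\,d\si\lesssim s\alpha.
\end{align*}
This proves (\ref{quant}).

Now let $\D_0=\D(x_0,2r)$ and $\D_j=\D(x,2^{1-j}r)$ for $j\ge1$. The mean of $|\nu-N|$ over $4\D_j$ is at most $C(j+1)\delta(8r)$, so $|J(\D_j)|\lesssim(j+1)2^{-j}r\delta(8r)$. By the choice of $\lambda$, consecutive intervals $J(\D_j)$ intersect, and they converge to the point $h(x)$. Therefore $\dist(h(x),J(\D_0))\lesssim r\delta(8r)$. The same holds for $y$, and the lemma follows.
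\end{proof}

For Ahlfors regular boundaries the next statement is known; see \cite{BEGTZ,MMMMM}.

\begin{lemma}\label{small}
There is $\delta_n>0$ such that if $\|\nu\|_{BMO}\le\delta_n$, then $\Om$ is uniformly rectifiable with constants depending only on $n$. If $\Om$ is bounded and $\nu\in VMO$, then $\Om$ is uniformly rectifiable.
\end{lemma}

\begin{proof}
If $\osc(\nu;\D)\le\gamma\le1/2$, then $|\nu_\D|\ge1/2$, and $N=\nu_\D/|\nu_\D|$ satisfies $(|\nu-N|)_\D\le2\gamma$. So Lemma \ref{reg} shows that $\si$ is Ahlfors regular. In the first case it applies at all scales, with dimensional constants. In the second it applies at small scales, which suffices because $\Sigma$ is compact.

By Lemma \ref{height}, $\Sigma$ is $\eta_n$-flat below $R$, where $R=\infty$ in the first case and $R$ is small in the second. By (\ref{sides}), the balls $B(x\pm re/2,r/4)$ lie in different components of $\R^n\setminus\Sigma$ for $r<R$. It remains to apply (B).
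\end{proof}

\begin{lemma}\label{cald}
Let $\Om$ be uniformly rectifiable, let $h$ be $L$-Lipschitz on $\R^n$, and set
$$
\mathcal C_hf(x)=\sup_{t>0}\Big|\int_{|x-y|>t}\frac{h(x)-h(y)}{|x-y|^n}f(y)\,d\si(y)\Big|.
$$
Then $\|\mathcal C_hf\|_{L^q(\si)}\lesssim L\|f\|_{L^q(\si)}$ for $1<q<\infty$.
\end{lemma}

\begin{proof}
We may take $L=1$. The map $\Gamma(x)=(x,h(x))$ is bi-Lipschitz. Hence $\Gamma(\Sigma)\subset\R^{n+1}$ is uniformly rectifiable, and the image of $\si$ is comparable to $\mathcal H^d|_{\Gamma(\Sigma)}$. Let $\psi\in C_c^\infty(\R)$ be even and equal to $1$ on $[-1,1]$. The kernel $k(z,u)=u|z|^{-n}\psi(u/|z|)$ is as in (A), and $k(\Gamma(x)-\Gamma(y))$ is the kernel of $\mathcal C_h$. The truncations by $|x-y|$ and by $|\Gamma(x)-\Gamma(y)|$ differ by at most $CMf(x)$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{comp}}\label{proofs}

\subsection{Proof of Theorem \ref{main}, part (i)}\label{parti}
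With $C_0$ from (\ref{jn}), put
$$\delta^*(r)=\sum_{j\ge1}j2^{-j}\delta(32C_02^jr).$$
This function is nondecreasing, $\delta^*\le2\|\nu\|_{BMO}$, and $\delta^*(0+)=2\delta(0+)$.

\begin{prop}\label{sharp}
Let $\Om$ be uniformly rectifiable and $1<q<\infty$. If $f$ is bounded and has bounded support, then for every $\D=\D(x_0,r)$,
$$\osc(Kf;\D)\lesssim\delta^*(r)\inf_\D M_qf.$$
\end{prop}

Part (i) is a quick consequence. If $\Sigma$ is unbounded, then $M^\#(Kf)\lesssim\|\nu\|_{BMO}M_qf$, and we apply (\ref{fs}) with some $q<p$. If $\Sigma$ is bounded, then $\int\nu\,d\si=0$ by (\ref{gg}). Thus $\|\nu\|_{BMO}\ge1$, and (\ref{upper}) follows from (A).

\begin{proof}[Proof of Proposition \ref{sharp}]
The splitting is the one used for commutators in \cite{J}. The local part is treated by Lipschitz truncation, in the spirit of C.\,P.~Calder\'on \cite{Ca} and of the Semmes decomposition \cite{Se}. Write $f=f_1+f_2$ with $f_1=f\chi_{2\D}$.

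\emph{The local part.} Fix any $\delta_1>\delta(64C_0r)$. We show that
\begin{equation}\label{loc}
(|Kf_1|)_\D\lesssim\delta_1(|f|^q)_{2\D}^{1/q}.
\end{equation}
Let $h(z)=\ip z{\nu_\D}$. Writing $\nu(y)=(\nu(y)-\nu_\D)+\nu_\D$, we get
$$\omega|Kf_1|\le\sum_{i=1}^nR_i^*\big((\nu-\nu_\D)_if_1\big)+\mathcal C_hf_1,$$
where $R_i^*$ is the maximal truncated operator with kernel $z_i/|z|^n$. The sum satisfies (\ref{loc}), by (A) with an exponent in $(1,q)$, H\"older's inequality and (\ref{jn}).

To estimate $\mathcal C_hf_1$, let $g=\delta_1+M(|\nu-\nu_\D|\chi_{7\D})$. For $x\in\D$ and $y\in2\D$, Lemma \ref{height} applied to $\D(x,2|x-y|)\subset7\D$ gives
\begin{equation}\label{haj}
|h(x)-h(y)|\le C_1g(x)|x-y|.
\end{equation}
Put $G_k=\{x\in\D:g(x)\le2^k\delta_1\}$ for $k\ge0$, and $G_{-1}=\emptyset$. By (\ref{jn}) with $s=2q'$ and the maximal theorem,
\begin{equation}\label{bad}
\si(\D\setminus G_{k-1})\lesssim2^{-2q'k}\si(\D).
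\end{equation}

Fix $k$ with $G_k\ne\emptyset$, and let $L=C_12^k\delta_1$. By (\ref{haj}), the restriction of $h$ to $G_k$ has an $L$-Lipschitz extension $\tilde h$ to $\R^n$, and $|h(y)-\tilde h(y)|\le2L\dist(y,G_k)$ for $y\in2\D$. Hence, for $x\in G_k$,
$$
\mathcal C_hf_1(x)\le\mathcal C_{\tilde h}f_1(x)+2L\int\frac{\dist(y,G_k)}{|x-y|^n}|f_1(y)|\,d\si(y).
$$
The last integral has $L^q(G_k)$ norm at most $C\|f_1\|_{L^q}$. This follows by duality, because
$$\int_{G_k}\frac{\dist(y,G_k)}{|x-y|^n}|\phi(x)|\,d\si(x)\lesssim M\phi(y).$$
Together with Lemma \ref{cald}, this gives $\|\mathcal C_hf_1\|_{L^q(G_k)}\lesssim2^k\delta_1\|f_1\|_{L^q}$. By H\"older's inequality and (\ref{bad}),
$$
\int_\D\mathcal C_hf_1\,d\si=\sum_{k\ge0}\int_{G_k\setminus G_{k-1}}\mathcal C_hf_1\,d\si\lesssim\sum_{k\ge0}2^{-k}\delta_1\|f_1\|_{L^q}\si(\D)^{1/q'}.
$$
So (\ref{loc}) holds.

\emph{The distant part.} Let $\D_j=2^{j+1}\D$ for $j\ge1$, and take $x,x'\in\D$ and $y\in\D_j\setminus2^j\D$. By Lemma \ref{height},
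\begin{align*}
|\ip{\nu(y)}{x-x'}|&\lesssim r\big(|\nu(y)-\nu_\D|+\delta(8r)\big),\\
|\ip{\nu(y)}{y-x'}|&\lesssim2^jr\big(|\nu(y)-\nu_{\D_j}|+\delta(2^{j+4}r)\big).
\end{align*}
Also $|\nu_\D-\nu_{\D_j}|\lesssim j\delta(2^{j+1}r)$. Therefore
$$
\Big|\frac{\ip{\nu(y)}{y-x}}{|x-y|^n}-\frac{\ip{\nu(y)}{y-x'}}{|x'-y|^n}\Big|\lesssim\frac{2^{-j}}{(2^jr)^d}\big(|\nu(y)-\nu_{\D_j}|+j\delta(2^{j+4}r)\big).
$$
We integrate this against $|f|$, use H\"older's inequality and (\ref{jn}), and sum over $j$. The result is $|Kf_2(x)-Kf_2(x')|\lesssim\delta^*(r)\inf_\D M_qf$. Combined with (\ref{loc}), it proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{main}, part (ii)}
We prove a local statement, which will also serve for Theorem \ref{comp}.

\begin{prop}\label{lower}
There are $\e_n,c_n>0$ such that the following is true. Let $1<p<\infty$, $0<R\le\infty$ and $\e\le\e_n$. Assume that (\ref{test}) holds for all Borel sets $F$ with $\diam F<R$. Then, for all $x\in\Sigma$ and $r<R/c_n$,
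$$c_n^{-1}\le\Theta(x,r)\le c_n\qquad\text{and}\qquad\osc(\nu;\D(x,r))\le c_n\e.$$
\end{prop}

For $\e\le\e_n$, part (ii) is the case $R=\infty$. For $\e>\e_n$ it is trivial, since $\|\nu\|_{BMO}\le2$. This also gives the left inequality in (\ref{equiv}). The right one follows from Lemma \ref{small} and part (i) if $\|\nu\|_{BMO}\le\delta_n$, and is trivial otherwise.

The proof of the proposition rests on the following version of the median method. Set $A=10n$.

\begin{lemma}\label{median}
For every $\D=\D(x,\rho)$ there are Borel sets $F_1,\dots,F_L\subset\D$, with $L\le2\cdot9^{n+1}$, such that for all $z$ with $|z-x|\ge A\rho$,
$$
\int_\D|\ip{\nu(y)}{y-z}|\,d\si(y)\le8\omega|z-x|^n\max_l|K\chi_{F_l}(z)|.
$$
\end{lemma}

\begin{proof}
The functions $u_z(y)=\ip{\nu(y)}{y-z}$, $z\in\R^n$, span a subspace $V$ of $L^1(\D,\si)$ of dimension at most $n+1$. The unit sphere of $V$ has a $\frac14$-net with at most $9^{n+1}$ elements. Let $F_l$ be the sets $\{v>0\}$ and $\{v<0\}$, where $v$ runs over this net.

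If $u\in V$ has norm $1$, pick $v$ in the net with $\|u-v\|_{L^1}\le\frac14$. One of the two sets associated with $v$ satisfies $|\int_{F_l}v\,d\si|\ge\frac12$, and then $|\int_{F_l}u\,d\si|\ge\frac14$. Thus for every $z$ there is $l$ such that $|\int_{F_l}u_z\,d\si|\ge\frac14\|u_z\|_{L^1}$. Now
$$
\omega|z-x|^nK\chi_{F_l}(z)=\int_{F_l}u_z(y)\frac{|z-x|^n}{|z-y|^n}\,d\si(y),
$$
and for $|z-x|\ge A\rho$ the fraction differs from $1$ by at most $\frac18$. So the right-hand side has absolute value at least $\frac18\|u_z\|_{L^1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
We decrease $\e_n$ several times along the way.

\vskip 1mm
\emph{Step 1: the lower density bound.} We show that
\begin{equation}\label{ld}
\Theta(x,r)\ge c\qquad(x\in\Sigma,\ r<R/2).
\end{equation}
Let $x\in\partial^*\Om$ and $r<R/2$. Let $\varphi$ be a smooth, radially nonincreasing function centered at $x$, equal to $1$ on $B(x,r/2)$, supported in $B(x,r)$, and with $|\nabla\varphi|\le4/r$. It is an average of the functions $\chi_{B(x,\rho)}$, $r/2<\rho<r$, which all coincide on $B(x,r/2)$. Hence (\ref{test}) and Minkowski's inequality give
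\begin{equation}\label{kphi}
\int_{B(x,r/4)}|K\varphi|^p\,d\si\le\e^p\si(B(x,r)).
\end{equation}

Let $y\in\partial^*\Om\cap B(x,r/4)$ be a point where $K\varphi(y)$ exists. Put $G(z)=(z-y)/(\omega|z-y|^n)$, so that $\operatorname{div}G$ is the Dirac mass at $y$. Let $\psi_t(z)=\psi(|z-y|/t)$, where $\psi$ is smooth and nondecreasing, vanishes near $0$, and equals $1$ on $[1,\infty)$. Apply (\ref{gg}) to $X=\varphi\psi_tG$ and let $t\to0$.

The boundary integral is an average of truncations of $K\varphi(y)$, so it tends to $K\varphi(y)$. The function $\ip{\nabla\psi_t}G$ is radial about $y$ and has integral $1$, so its integral over $\Om$ tends to $\frac12$ by De Giorgi's theorem. Since $\int_{\R^n}\ip{\nabla\varphi}G=-1$, we obtain
$$
K\varphi(y)=\frac12+\int_\Om\ip{\nabla\varphi}G\,dz=-\frac12-\int_{\R^n\setminus\Om}\ip{\nabla\varphi}G\,dz.
$$
As $|\ip{\nabla\varphi}G|\le cr^{-n}\chi_{B(x,r)}$, it follows that $|K\varphi(y)|\ge\frac12-c\,m(x,r)$.

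By (\ref{iso}), there is $\theta=\theta(n)$ such that $\Theta(x,r)\le\theta$ implies $|K\varphi|\ge\frac14$ $\si$-a.e.\ on $B(x,r/4)$. In that case (\ref{kphi}) gives $\si(B(x,r/4))\le(4\e)^p\si(B(x,r))$. For $\e\le4^{-n}/2$ this yields (\ref{decay}) for $r<R/2$, and (\ref{ld}) follows.

\vskip 1mm
\emph{Step 2: almost tangent chords.} Let $\D=\D(x,\rho)$ with $\rho<R/2$, and let $z_0\in\Sigma$ satisfy $(A+1)\rho\le|z_0-x|\le D\rho$. We claim that there is $z\in\D(z_0,\rho)$ such that
\begin{equation}\label{chord}
\frac1{\si(\D)}\int_\D|\ip{\nu(y)}{y-z}|\,d\si(y)\le cD^n\e\rho.
\end{equation}
Take the sets $F_l$ from Lemma \ref{median}. By (\ref{test}), the function $\max_l|K\chi_{F_l}|$ has $L^p(\si)$ norm at most $L\e\si(\D)^{1/p}$. So at some $z\in\D(z_0,\rho)$ it is at most $L\e\si(\D)^{1/p}\si(\D(z_0,\rho))^{-1/p}$. For this $z$, Lemma \ref{median} bounds the left-hand side of (\ref{chord}) by
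$$c(D\rho)^n\e\,\si(\D)^{-1/p'}\si(\D(z_0,\rho))^{-1/p}.$$
Both measures appear with negative exponents, so (\ref{ld}) proves the claim.

\vskip 1mm
\emph{Step 3: flatness.} Let $T=100n$. Fix $\eta=\eta(n)\le\eta_n$ so small that $2T\eta\le1$ and $4Tc_n\eta\le1/15$, where $c_n$ is the constant in (\ref{bary}). We show that $\Sigma$ is $\eta$-flat below $R/2$.

Let $x\in\Sigma$, $r<R/2$, and $\rho=\kappa r$ with $\kappa=\eta/(A+1)$. Choose a maximal $\rho$-separated subset of $\D(x,r)\setminus B(x,(A+1)\rho)$. It has at most $c\kappa^{-n}$ points. Applying Step 2 with $D=1/\kappa$ to each of them, we get points $z_k$ such that the mean over $y\in\D(x,\rho)$ of
$$\sum_k|\ip{\nu(y)}{y-z_k}|$$
is at most $c\kappa^{-2n}\e\rho$. This is at most $\rho$ if $\e_n$ is small. Pick $y\in\partial^*\Om\cap B(x,\rho)$ at which the sum is at most $\rho$.

Every $z\in\D(x,r)$ lies either in $B(x,(A+1)\rho)$ or within $2\rho$ of some $z_k$. In the second case $|\ip{z-x}{\nu(y)}|\le4\rho$. In both cases, therefore, $|\ip{z-x}{\nu(y)}|\le(A+1)\rho=\eta r$. In particular, Lemma \ref{flat} is now available.

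\vskip 1mm
\emph{Step 4: the normal up to sign.} For unit vectors $a,b$ write $|a\wedge b|=|a-\ip abb|$. This is the norm of the difference of the orthogonal projections onto $\R a$ and $\R b$, so it satisfies the triangle inequality. We show that for $x\in\Sigma$ and $r<R/(4T)$ there is a unit vector $N=N(x,r)$ such that
\begin{gather}
\int_{B(x,r)}|\nu\wedge N|\,d\si\le c\e\,\si(B(x,r)),\label{tilt}\\
|\beta(y,s)-N|\le\tfrac1{10}\qquad(y\in\Sigma,\ B(y,s)\subset B(x,r),\ s\ge r/2).\label{orient}
\end{gather}

Let $e=e(x,2Tr)$ be given by Lemma \ref{flat}, and let $e_1,\dots,e_d$ be an orthonormal basis of $e^\perp$. By (\ref{sides}), each segment $\{x\pm Tre_i+te:|t|\le2r\}$ meets $\Sigma$, and it does so at a point with $|t|\le r$. Apply Step 2 to these points, with $\rho=r$ and $D=T+1$. We obtain points $z_i^\pm$ that satisfy (\ref{chord}) and lie within $2r$ of $x\pm Tre_i$. The vectors $v_i=(z_i^+-z_i^-)/(2Tr)$ then satisfy
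\begin{equation}\label{vi}
|v_i-e_i|\le2/T,\qquad\int_{B(x,r)}|\ip\nu{v_i}|\,d\si\le c\e\,\si(B(x,r)).
\end{equation}
The first inequality implies that
\begin{equation}\label{frame}
\Big(\sum_i\ip w{v_i}^2\Big)^{1/2}\ge|w-\ip wee|-\frac{|w|}{50}\qquad(w\in\R^n).
\end{equation}

Let $N$ be a unit vector orthogonal to all the $v_i$, with $\ip Ne\ge0$. By (\ref{frame}), $|N\wedge e|\le1/50$, and so $|N-e|\le1/30$. Now (\ref{orient}) follows from (\ref{bary}) and the choice of $\eta$. Next, if $w\perp N$, then $|\ip we|\le|w|/30$, and the right-hand side of (\ref{frame}) is at least $|w|/2$. Taking $w=\nu-\ip\nu NN$, we get $|\nu\wedge N|\le2\sum_i|\ip\nu{v_i}|$. Thus (\ref{tilt}) follows from (\ref{vi}).

\vskip 1mm
\emph{Step 5: the sign.} Let $x\in\Sigma$, $r<R/(8T)$ and $N=N(x,2r)$. Consider the set
$$E=\{y\in\partial^*\Om\cap B(x,r):\ip{\nu(y)}N<0\}.$$
Fix $y\in E$. By (\ref{orient}), the continuous function $s\mapsto\ip{\beta(y,s)}N$ is positive at $s=r$. Its limit as $s\to0$ is negative. Hence it vanishes at some $s=s_y\in(0,r)$.

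By (\ref{orient}) again, $N'=N(y,s_y)$ satisfies $|\ip{N'}N|\le1/10$, so that $|N\wedge N'|\ge9/10$. Since $|\nu\wedge N|\ge|N\wedge N'|-|\nu\wedge N'|$, estimate (\ref{tilt}) for the ball $B(y,s_y)$ gives
$$
\int_{B(y,s_y)}|\nu\wedge N|\,d\si\ge\Big(\frac9{10}-c\e\Big)\si(B(y,s_y))\ge\frac12\si(B(y,s_y)).
$$
These balls are contained in $B(x,2r)$. By the Besicovitch covering theorem and (\ref{tilt}),
$$\si(E)\le c\int_{B(x,2r)}|\nu\wedge N|\,d\si\le c\e\,\si(B(x,2r)).$$
Where $\ip\nu N\ge0$ we have $|\nu-N|\le\sqrt2\,|\nu\wedge N|$. Consequently,
\begin{equation}\label{final}
\int_{B(x,r)}|\nu-N|\,d\si\le c\e\,\si(B(x,2r))\qquad(x\in\Sigma,\ r<R/(8T)).
\end{equation}

If $c\e_n\le\gamma_n$, then Lemma \ref{reg} applies, and it gives both bounds for $\Theta(x,r)$ when $r<R/(16T)$. For $r<R/(32T)$ we therefore have $\si(B(x,2r))\le c\si(B(x,r))$, and (\ref{final}) yields $\osc(\nu;\D(x,r))\le c\e$. The proposition is proved.
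\end{proof}

\subsection{Proof of Theorem \ref{comp}}
Assume that $K$ is bounded on $L^p(\si)$, and let $\e>\|K\|_{p,{\rm ess}}$. We claim that, for some $R>0$, (\ref{test}) holds whenever $\diam F<R$. Otherwise there are sets $F_k$ with $\diam F_k\to0$ such that the unit vectors $f_k=\si(F_k)^{-1/p}\chi_{F_k}$ satisfy $\|Kf_k\|_{L^p}>\e$. Since $\si$ is finite and has no atoms, $\si(F_k)\to0$. So $f_k\to0$ weakly, and $\limsup\|Kf_k\|_{L^p}\le\|K\|_{p,{\rm ess}}$, a contradiction.

Proposition \ref{lower} now gives $\delta(0+)\le c_n\e$ (this is trivial if $\e>\e_n$). Hence $\delta(0+)\le c_n\|K\|_{p,{\rm ess}}$. In particular, if $K$ is compact, then $\nu\in VMO$.

Assume next that $\Om$ is uniformly rectifiable. For small $\rho$, take a maximal $\rho$-separated set $\{x_i\}\subset\Sigma$ and a Borel partition $\{S_i\}$ of $\Sigma$ with $\D(x_i,\rho/2)\subset S_i\subset\D(x_i,\rho)$. Let $P$ be the corresponding averaging operator, which has finite rank. Fix $1<q<p$ and a bounded function $f$, and put
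$$u=Kf,\qquad g=u-Pu,\qquad H=\delta^*(3\rho)M_qf.$$

Consider $\D=\D(x_0,r)$. If $r\le\rho$, then every $S_i$ that meets $\D$ lies in $\D^*=\D(x_0,3\rho)$ and has comparable measure. By Proposition \ref{sharp},
$$\osc(g;\D)\lesssim\osc(u;\D)+\osc(u;\D^*)\lesssim\inf_\D H.$$
If $r>\rho$, then the same proposition gives
$$
\int_\D|g|\,d\si\lesssim\sum_{S_i\cap\D\ne\emptyset}\si(S_i)\osc(u;\D(x_i,\rho))\lesssim\int_{3\D}H\,d\si.
$$
Thus $M^\#g\lesssim MH$ almost everywhere. Since $\int g\,d\si=0$, (\ref{fs}) shows that $\|K-PK\|_p\lesssim\delta^*(3\rho)$. Letting $\rho\to0$, we obtain $\|K\|_{p,{\rm ess}}\lesssim\delta(0+)$.

Finally, if $\nu\in VMO$, then $\Om$ is uniformly rectifiable by Lemma \ref{small}, and the last estimate shows that $K$ is compact. \qed

\section{Remarks and complements}\label{rem}

\begin{remark}
The minimum in (\ref{equiv}) cannot be removed. Let $\Om=\bigcup_{k=1}^m\{2k-1<x_n<2k\}$ and $f=\ip\nu{e_n}\chi_{\{|x'|<L\}}$. Let $x$ lie on the hyperplane $x_n=k$, with $|x'|<L/2$. As $L\to\infty$, each hyperplane above $x$ contributes $\frac12+o(1)$ to $Kf(x)$, and each one below contributes $-\frac12+o(1)$. So $Kf(x)=m-k+\frac12+o(1)$. It follows that $\|K\|_p\ge cm$, while $\|\nu\|_{BMO}\le2$.
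\end{remark}

\begin{remark}
Proposition \ref{lower} also gives a counterpart of Janson's theorem \cite{J} on $L^p\to L^q$ bounds for commutators. Let $\Om$ be bounded, $1<p<q<\infty$, and $\alpha=d(1/p-1/q)\le1$. Then \emph{$K$ is bounded from $L^p(\si)$ to $L^q(\si)$ if and only if $\nu$ agrees $\si$-a.e.\ with an $\alpha$-H\"older function on $\Sigma$.}

Indeed, if $K$ is bounded, then (\ref{test}) holds in $L^q$ for $\diam F<R$, with
$$\e(R)=C\sup_{x\in\Sigma}\si(B(x,R))^{\alpha/d}.$$
Since $\e(R)\to0$ as $R\to0$, Proposition \ref{lower} shows that $\si$ is Ahlfors regular. Hence $\e(R)\lesssim R^\alpha$. A second application gives $\delta(r)\lesssim r^\alpha$, which is Campanato's form of the H\"older condition.

Conversely, if $\nu$ is $\alpha$-H\"older, then $\si$ is Ahlfors regular by Lemma \ref{small}, and Lemma \ref{height} gives $|\ip{\nu(y)}{y-x}|\lesssim|x-y|^{1+\alpha}$. So $K$ is dominated by the fractional integral of order $\alpha$ on $\Sigma$.
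\end{remark}

\begin{remark}
Both theorems remain true for the double layer operator of the Stokes system. Its kernel is a constant multiple of
$$\ip{\nu(y)}{y-x}\,\frac{(x-y)\otimes(x-y)}{|x-y|^{n+2}}.$$
The trace of this matrix is $\omega$ times the kernel of $K$, so the lower bounds carry over. As for the upper bounds, the only properties of the factor $|z|^{-n}$ used in Lemma \ref{cald} and Proposition \ref{sharp} are that it is even, smooth away from the origin, and homogeneous of degree $-n$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BEGTZ} S. Bortz, M. Engelstein, M. Goering, T. Toro and Z. Zhao, Two-phase free boundary problem for Poisson kernels, \emph{Indiana Univ. Math. J.} 71 (2022).

\bibitem{Ca} C. P. Calder\'on, On commutators of singular integrals, \emph{Studia Math.} 53 (1975), 139--174.

\bibitem{CRW} R. R. Coifman, R. Rochberg and G. Weiss, Factorization theorems for Hardy spaces in several variables, \emph{Ann. of Math.} 103 (1976), 611--635.

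\bibitem{D82} G. David, Courbes corde-arc et espaces de Hardy g\'en\'eralis\'es, \emph{Ann. Inst. Fourier} 32 (1982), 227--239.

\bibitem{D91} G. David, \emph{Wavelets and singular integrals on curves and surfaces}, Lecture Notes in Math. 1465, Springer, 1991.

\bibitem{DJ} G. David and D. Jerison, Lipschitz approximation to hypersurfaces, harmonic measure, and singular integrals, \emph{Indiana Univ. Math. J.} 39 (1990), 831--845.

\bibitem{DS} G. David and S. Semmes, \emph{Analysis of and on uniformly rectifiable sets}, Amer. Math. Soc., 1993.

\bibitem{FJR} E. B. Fabes, M. Jodeit and N. M. Rivi\`ere, Potential techniques for boundary value problems on $C^1$-domains, \emph{Acta Math.} 141 (1978), 165--186.

\bibitem{Ho} S. Hofmann, On singular integrals of Calder\'on-type in $\R^n$, and BMO, \emph{Rev. Mat. Iberoamericana} 10 (1994), 467--505.

\bibitem{HMT} S. Hofmann, M. Mitrea and M. Taylor, Singular integrals and elliptic boundary problems on regular Semmes--Kenig--Toro domains, \emph{Int. Math. Res. Not.} (2010), 2567--2865.

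\bibitem{Hy} T. Hyt\"onen, The $L^p$-to-$L^q$ boundedness of commutators with applications to the Jacobian operator, \emph{J. Math. Pures Appl.} 156 (2021), 351--391.

\bibitem{J} S. Janson, Mean oscillation and commutators of singular integral operators, \emph{Ark. Mat.} 16 (1978), 263--270.

\bibitem{KT} C. Kenig and T. Toro, Harmonic measure on locally flat domains, \emph{Duke Math. J.} 87 (1997), 509--551.

\bibitem{LOR} A. K. Lerner, S. Ombrosi and I. P. Rivera-R\'ios, Commutators of singular integrals revisited, \emph{Bull. Lond. Math. Soc.} 51 (2019), 107--119.

\bibitem{LL} J. Li and K. Li, Complex median method, arXiv:2609.28088.

\bibitem{Mag} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge Univ. Press, 2012.

\bibitem{MMMMM} J. J. Mar\'in, J. M. Martell, D. Mitrea, I. Mitrea and M. Mitrea, \emph{Singular integral operators, quantitative flatness, and boundary problems}, Progress in Math. 344, Birkh\"auser, 2022.

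\bibitem{Mar} J. M. Martell, Sharp maximal functions associated with approximations of the identity in spaces of homogeneous type and applications, \emph{Studia Math.} 161 (2004), 113--145.

\bibitem{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge Univ. Press, 1995.

\bibitem{GHA} D. Mitrea, I. Mitrea and M. Mitrea, \emph{Geometric harmonic analysis V}, Springer, 2023.

\bibitem{Se} S. Semmes, Chord-arc surfaces with small constant. I, \emph{Adv. Math.} 85 (1991), 198--223.

\bibitem{Si} L. Simon, Schauder estimates by scaling, \emph{Calc. Var. Partial Differential Equations} 5 (1997), 391--407.

\bibitem{To} X. Tolsa, Jump formulas for singular integrals and layer potentials on rectifiable sets, \emph{Proc. Amer. Math. Soc.} 148 (2020), 4755--4767.

\bibitem{U} A. Uchiyama, On the compactness of operators of Hankel type, \emph{T\^ohoku Math. J.} 30 (1978), 163--171.

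\end{thebibliography}

\end{document}
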